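\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\DD}{\mathrm D}

\begin{document}

\title[A preparation theorem for vector fields]{A preparation theorem for holomorphic vector fields, and universal families of doubly-resonant saddle-nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}

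\begin{abstract}
We prove that every germ of a holomorphic vector field, in any dimension, is analytically conjugate to one which is polynomial in one of the variables. If the germ has a smooth separatrix, we obtain an explicit form whose degree is fixed by the multiplicity of that separatrix. In particular, every germ with a non-nilpotent linear part is conjugate to a vector field which is affine in one variable, whatever its resonances and small divisors. For irregular systems this gives a nonlinear version of Birkhoff's standard form. We also show that the doubly-resonant saddle-nodes classified by Bittmann, which include the singularities at infinity of the Painlev\'e equations, are conjugate to systems which are quadratic in the independent variable. In the Hamiltonian case the conjugacy is transversally symplectic.
\end{abstract}

\maketitle

\section{Introduction}

We study germs of holomorphic vector fields vanishing at the origin of $\C^{n+1}$. In coordinates $(x,y)=(x,y_1,\dots,y_n)$, with $\p_j:=\p/\p y_j$, they read
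\begin{equation}\label{eq:X}
X=f_0(x,y)\,\p_x+\sum_{j=1}^n f_j(x,y)\,\p_j .
\end{equation}
Our motivating example is the \textbf{doubly-resonant saddle-node}
\begin{equation}\label{eq:Y}
Y=x^2\p_x+\big(-\lambda y_1+F_1(x,y)\big)\p_1+\big(\lambda y_2+F_2(x,y)\big)\p_2
\end{equation}
in $\C^3$, where $\lambda\neq0$ and $F_1,F_2$ have order at least two. It describes the irregular singular point at infinity of the first five Painlev\'e equations, for generic parameters. Under two assumptions recalled below, Bittmann \cite{B} classifies these germs by a pair of Stokes diffeomorphisms, in the manner of Martinet--Ramis \cite{MR} and Stolovitch \cite{St96}. These invariants tell when two germs are conjugate, but they do not display a vector field in a given class. An explicit universal family for analytic changes of coordinates is considered out of reach in \cite[\S1.1]{B}. We construct such families, for \eqref{eq:Y} and in fact for all germs \eqref{eq:X}.

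\bigskip

Results of this kind are known in three other settings. Levinson \cite{Lev} made any germ of a function polynomial in one variable by a change of coordinates. Birkhoff \cite{Bi1,Bi2} made a linear system $x^{r+1}y'=A(x)y$ polynomial in $x$, and claimed that degree $r$ can be reached. This claim fails for some reducible systems \cite{Ma}, and holds for irreducible ones by a theorem of Bolibruch \cite{Bo}; see the survey \cite{Ba}. Finally, Loray \cite{Lo} proved a preparation theorem for foliations of codimension one. It makes every planar vector field polynomial in one variable, up to a non-vanishing factor. Sharper planar forms are due to Str\'o\.zyna and \.Zo\l\k{a}dek \cite{SZ} for nilpotent singularities, and to Sch\"afke and Teyssier \cite{ST} for saddle-nodes with a convergent center manifold.

Loray's proof glues foliated manifolds and relies on the codimension being one. For vector fields in dimension three or more, we know of no earlier result which applies to all germs, or to all germs with a non-zero eigenvalue.

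\subsection{Scope of the paper}

By a \textbf{universal family} for a set of germs we mean a family which meets each of its analytic conjugacy classes. We do not ask that it meet each class only once. Proposition \ref{prop:borel} shows that this cannot be arranged in a Borel way, already for the germs \eqref{eq:Y}.

All our proofs start with a \emph{twist} $y\mapsto e^{q(x)}y$, where $q$ is a polynomial. This change of coordinates is analytic at the origin and adds a radial term to the vector field. For a suitable $q$, the new term dominates the homological equation. That equation can then be solved modulo polynomials in $x$, with a gain of one derivative in $y$. The eigenvalues of $X$ never appear in a denominator.

The use of a large exponential twist comes from \'Ecalle's canonical-spherical synthesis \cite{Ec}; see also Teyssier \cite{Te}. There it serves to realize prescribed Stokes data, and we follow that idea in the proof of Theorem \ref{thm:quad}. The other theorems use no Stokes data and no formal normalization. In their proofs the gain of a derivative plays the role of Stolovitch's big denominators \cite{St16}.

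\subsection{Definitions and previous results}

We write $|y|=\max_j|y_j|$, and $|k|=k_1+\dots+k_n$ for $k\in\mathbb N^n$. Two germs $Z$ and $X$ are \textbf{conjugate} if $\DD\Phi\cdot Z=X\circ\Phi$ for a germ of a biholomorphism $\Phi$. The map $\Phi$ is \textbf{fibered} if it preserves $x$; we then identify it with its $y$-component.

\begin{defn}
A \textbf{smooth separatrix} of $X$ is a smooth analytic invariant curve through the origin on which $X$ does not vanish identically. Its \textbf{multiplicity} is the order at the origin of the restriction of $X$ to this curve.
\end{defn}

\begin{defn}[\cite{B}]
Let $Y$ be as in \eqref{eq:Y}.
\begin{itemize}
\item The \textbf{residue} $a$ of $Y$ is the sum of the coefficients of $xy_1$ in $F_1$ and of $xy_2$ in $F_2$. The germ is \textbf{non-degenerate} if $a\notin\mathbb Q_{\le0}$, and \textbf{strictly non-degenerate} if $\Re a>0$.
\item It is \textbf{div-integrable} if the foliation it induces on $\{x=0\}$ is linearizable.
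\item It is \textbf{transversally Hamiltonian} if $\p_1F_1+\p_2F_2=x$. It is then strictly non-degenerate and div-integrable.
\end{itemize}
A fibered map $\Phi$ is \textbf{transversally symplectic} if $\det\DD_y\Phi=1$.
\end{defn}

Put $v=y_1y_2$ and
\[
\Sigma=\{x\ne0:|\arg x|<\tfrac\pi4\},\qquad U_+=\{x\ne0:-\tfrac\pi4<\arg x<\tfrac{5\pi}4\},\qquad U_-=-U_+ ,
\]
so that $U_+\cap U_-=\Sigma\cup(-\Sigma)$. The following statement gathers Theorems 1.4, 1.9 and 1.21 of \cite{B}, together with Lemma 4.14 of \cite{B} and the expansions obtained in its proof.

\begin{thm}[Bittmann]\label{thm:B}
Let $Y$ be as in \eqref{eq:Y}, with $\lambda=1$.
\begin{enumerate}
\item If $Y$ is non-degenerate, there is a unique formal fibered map tangent to the identity which takes $Y$ to a field of the form
\[
Y_0=x^2\p_x+\big(-1+a_1x+c_1(v)\big)y_1\p_1+\big(1+a_2x+c_2(v)\big)y_2\p_2 ,
\]
with $c_j\in v\C[[v]]$ and $a_1+a_2=a$.
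\item If $Y$ is strictly non-degenerate and div-integrable, then $c:=c_2=-c_1$ converges. There are fibered holomorphic maps $\Phi_\pm=\Id+O(\|(x,y)\|^2)$, defined for small $(x,y)$ with $x\in U_\pm$, which take $Y$ to $Y_0$. They are transversally symplectic if $Y$ is transversally Hamiltonian.
\item In case (2), the Stokes diffeomorphisms $\Psi^+=\Phi_+\circ\Phi_-^{-1}$ over $\Sigma$ and $\Psi^-=\Phi_-\circ\Phi_+^{-1}$ over $-\Sigma$ satisfy
\[
|\Psi^\pm(x,y)-y|\le Ae^{-B/|x|}
\]
for small $(x,y)$ and some $A,B>0$. The first component of $\Psi^+-y$ contains only monomials $y^k$ with $k_1\ge k_2+2$, and the second only monomials with $k_1\ge k_2$. The same holds for $\Psi^-$ with the indices $1$ and $2$ exchanged.
\end{enumerate}
\end{thm}

\subsection{Main results}

Our first theorem needs no hypothesis.

\begin{thm}\label{thm:general}
Every germ \eqref{eq:X} is conjugate to a vector field whose components belong to $\C\{y\}[x]$. If $f_0=x^{r+1}$, the conjugacy can be chosen fibered.
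\end{thm}

One variable cannot be replaced by two (Proposition \ref{prop:two}). The degree in Theorem \ref{thm:general} depends on $X$, and we have no bound for it in general. A smooth separatrix gives both a bound and an explicit form.

\begin{thm}\label{thm:sep}
Suppose that $X$ has a smooth separatrix of multiplicity $\mu$. Then $X$ is conjugate to
\begin{equation}\label{eq:Zsep}
Z=u(x)\bigg(W(x,y)\Big(\p_x+\sum_{j=1}^nD_jy_j\p_j\Big)+\sum_{i=0}^{\mu-1}x^iR_i\bigg),
\end{equation}
where:
\begin{itemize}
\item $W=x^\mu+\sum_{i<\mu}p_i(y)x^i$ is a Weierstrass polynomial, that is, $p_i\in\C\{y\}$ and $p_i(0)=0$;
\item the $R_i$ are germs of holomorphic vector fields in $y$ alone, vanishing at $y=0$;
\item the $D_j$ are positive constants;
\item $u$ is a non-zero constant if $\mu=1$, and $u=1+\nu x$ with $\nu\in\C$ if $\mu\ge2$.
\end{itemize}
\end{thm}

A non-zero eigenvalue provides a separatrix of multiplicity one. We thus obtain a universal family for all non-nilpotent singularities.

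\begin{cor}\label{cor:affine}
Suppose that the linear part of $X$ is not nilpotent, and let $\lambda$ be an eigenvalue of maximal modulus. Then $X$ is conjugate to
\[
\big(\lambda x+p(y)\big)\Big(\p_x+\sum_{j=1}^n(n+j-1)\,y_j\p_j\Big)+R ,
\]
where the function $p$ and the vector field $R$ depend on $y$ alone and vanish at $y=0$.
\end{cor}

For irregular systems we obtain Birkhoff's standard form with one more term, which is linear and diagonal.

\begin{cor}\label{cor:birk}
Suppose that $f_0=x^{r+1}$ with $r\ge0$, and that $X$ has an analytic invariant curve $y=\gamma(x)$ through the origin. Then a fibered map conjugates $X$ to
\[
x^{r+1}\p_x+R_0+xR_1+\dots+x^rR_r+x^{r+1}\sum_{j=1}^nD_jy_j\p_j ,
\]
with $R_i$ and $D_j$ as in Theorem \ref{thm:sep}. If $f_1,\dots,f_n$ are linear in $y$, the conjugacy and the $R_i$ can be chosen linear in $y$.
\end{cor}

The last term cannot be dropped, even for linear systems \cite{Ma}.

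\subsection{The doubly-resonant and transversally Hamiltonian cases}

By Corollary \ref{cor:affine}, every germ in $\C^3$ with eigenvalues $(0,-\lambda,\lambda)$, whether of the form \eqref{eq:Y} or not, is conjugate to
\[
\big(\lambda x+p(y)\big)\big(\p_x+2y_1\p_1+3y_2\p_2\big)+R ,
\]
where $R$ has eigenvalues $0$ and $-\lambda$. This conjugacy does not preserve the independent variable of \eqref{eq:Y}.

For fibered conjugacy, Theorem \ref{thm:general} makes every germ \eqref{eq:Y} polynomial in $x$. Corollary \ref{cor:birk} makes it quadratic if its center manifold converges. For the germs classified in \cite{B} this last condition can be removed.

\begin{thm}\label{thm:quad}
Let $Y$ be a strictly non-degenerate and div-integrable doubly-resonant saddle-node. Then a fibered map conjugates $Y$ to
\[
x^2\p_x+R_0+xR_1+\kappa x^2\big((y_1+b_1)\p_1-(y_2+b_2)\p_2\big),
\]
where $\kappa\ne0$, $b_1,b_2$ are constants, and $R_0,R_1$ are germs of holomorphic vector fields in $y$ with $R_0(0)=0$. If $Y$ is transversally Hamiltonian, the conjugacy can be chosen transversally symplectic.
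\end{thm}

\subsection{Outline of the paper}

Section \ref{sec:back} introduces the function spaces and recalls two classical tools.

Section \ref{sec:proofs} proves the main theorems, assuming Propositions \ref{prop:div} and \ref{prop:ext}.

Section \ref{sec:key} proves these two propositions.

Section \ref{sec:limits} shows that the results cannot be improved in two natural directions.

\section{Background}\label{sec:back}

\subsection{Algebras of functions on a square}

Let $\Delta=\{\xi\in\C:|\Re\xi|+|\Im\xi|<1\}$. This square contains the open disc of radius $1/\sqrt2$ and lies in the unit disc. For $h$ holomorphic and bounded on $\Delta$, let $|h|_\Delta$ be its supremum norm, and put
\[
h^\flat(\xi)=\frac{h(\xi)-h(0)}{\xi},\qquad I_mh(\xi)=\int_{-1}^{\xi}e^{-m(\xi-t)}h(t)\,dt\quad(m>0).
\]
Then
\begin{equation}\label{eq:Im}
|h^\flat|_\Delta\le3|h|_\Delta,\qquad(\p_\xi+m)I_mh=h,\qquad|I_mh|_\Delta\le\frac{\sqrt2}{m}|h|_\Delta .
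\end{equation}
The first bound follows from the maximum principle. The last one holds because $\Re(\xi-t)\ge|\xi-t|/\sqrt2$ on the segment from $-1$ to $\xi$.

Fix $\rho>0$ and an integer $s\ge1$, and set $\xi=(x/\rho)^s$. Let $\cA_s$ be the space of functions
\[
h=\sum_{i=0}^{s-1}(x/\rho)^i\,h_i(\xi),\qquad\|h\|:=\sum_i|h_i|_\Delta<\infty,
\]
with $h_i$ holomorphic on $\Delta$. Since $|\xi|_\Delta=1$, this is a Banach algebra, and $\|x\|\le\rho$. Its elements are holomorphic for $|x|<\rho/\sqrt2$, and are bounded there by their norm.

By \eqref{eq:Im}, we can write $h=h(0)+(x/\rho)\tilde h$ with $\|\tilde h\|\le3\|h\|$. Iterating, we get
\begin{equation}\label{eq:taylor}
h=J_\mu h+x^\mu Q_\mu h ,
\end{equation}
where $J_\mu h$ is the Taylor polynomial of degree less than $\mu$. The norms of $J_\mu$ and $Q_\mu$ are bounded in terms of $\rho$ and $\mu$, \emph{independently of $s$}.

Let $\cB$ be the Banach algebra of series $h=\sum_kh_k(x)y^k$ with $h_k\in\cA_s$ and $\|h\|:=\sum_k\|h_k\|<\infty$. For $\psi=(\psi_0,\dots,\psi_n)\in\cB^{n+1}$ we put
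\[
\|\psi\|=\sum_{j,k}\|\psi_{j,k}\|,\qquad\|\psi\|_1=\sum_{j,k}(1+|k|)\,\|\psi_{j,k}\| .
\]
For $V\in\cB^{n+1}$ we then have $\|\sum_{j\ge1}V_j\p_j\psi\|\le\|V\|\,\|\psi\|_1$. For a power series $g=\sum g_ix^i$ we write $|g|_R=\sum|g_i|R^i$.

\subsection{Bolibruch's theorem}

Consider a linear system $x^\mu y'=A(x)y$, with $\mu\ge1$ and $A$ holomorphic at $0$. It is \emph{irreducible} if no change $y\mapsto H(x)y$, with $H$ holomorphic and invertible at $0$, makes it block triangular.

\begin{thm}[\cite{Bo}; see also {\cite[\S20]{IY}}]\label{thm:Bo}
An irreducible system is equivalent, by such a change, to a system $x^\mu y'=B(x)y$ with $B$ polynomial of degree less than $\mu$.
\end{thm}

By induction on the dimension, any system is equivalent to a block upper triangular one whose diagonal blocks are irreducible. We may therefore assume that these blocks are polynomial of degree less than $\mu$. For $\mu=1$ the blocks have size one, by the classical triangular normal form at a simple pole.

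\subsection{The Cauchy--Heine transform}

Put $\chi(x)=\min(|x|^2,|x|^{-2})$.

\begin{lem}\label{lem:CH}
There is a constant $K_1$ with the following property. Let $g$ be holomorphic on $\Sigma\cup(-\Sigma)$, with $|g|\le\eps\chi$. Then there are functions $g_\pm$, holomorphic on $U_\pm$ and depending linearly on $g$, such that
\[
g_+-g_-=g,\qquad|g_\pm(x)|\le\frac{K_1\eps}{1+|x|}.
\]
They have a common limit at $0$, and depend holomorphically on parameters when $g$ does.
\end{lem}

\begin{proof}
For $\pm\Im x>0$ put $g_\pm(x)=\frac1{2\pi i}\int_{\mathbb R}\frac{g(t)\,dt}{t-x}$. Rotating the two half-lines continues $g_\pm$ to $U_\pm$, and the residue theorem gives $g_+-g_-=g$.

Given $x\in U_\pm$, rotate each half-line by $\pi/8$ or $-\pi/8$, so that it makes an angle at least $\pi/8$ with $x$. Then $g_\pm(x)$ equals the rotated integral, possibly plus or minus $g(x)$. On the new contour we have $|t-x|\ge(|t|+|x|)\sin\frac\pi{16}$, which gives the bound. By dominated convergence, both functions tend to $\frac1{2\pi i}\int_{\mathbb R}g(t)\,dt/t$ at $0$.
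\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{The twisted conjugacy equation}\label{sub:eq}

Suppose that $f_0(x,0)$ has finite order $\mu\ge1$. A vector field in one variable is determined up to conjugacy by its eigenvalue if $\mu=1$, and by $\mu$ and the residue of its dual form if $\mu\ge2$. The residue of $dx/(x^\mu(1+\nu x))$ is $(-\nu)^{\mu-1}$, which takes every complex value. After a change of the variable $x$ alone, we may thus assume
\begin{equation}\label{eq:axis}
f_0(x,0)=x^\mu u(x),
\end{equation}
with $u$ as in Theorem \ref{thm:sep}. If $f_0=x^{r+1}$, no change is needed and $u=1$. Write $f_j=\sum_kf_{j,k}(x)y^k$. Fix $\rho>0$ so small that $|1/u|_\rho<\infty$ and that the Taylor series of the $f_j$ converge absolutely for $|x|\le3\rho$ and small $y$.

Let $d_1,\dots,d_n$ be positive integers, let $d_0=0$, and let $q(x)$ be a polynomial. The \textbf{weight} of the monomial $y^k$ in the component of index $j$ is
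\[
w=w(j,k):=k_1d_1+\dots+k_nd_n-d_j .
\]
Put $\cD=\p_x+q'(x)\sum_jd_jy_j\p_j$, and define $L$ on vectors by $(L\psi)_j=(\cD-d_jq')\psi_j$. On a coefficient of weight $w$, the operator $L$ acts as $\p_x+wq'$.

We look for $\psi,V\in\cB^{n+1}$, with $V$ polynomial in $x$, such that
\begin{align}
\Phi&=\big(x+\psi_0,\ e^{-d_1q(x)}(y_1+\psi_1),\ \dots,\ e^{-d_nq(x)}(y_n+\psi_n)\big),\label{eq:Phi}\\
Z&=u(x)\Big((x^\mu+V_0)\,\cD+\sum_{j\ge1}V_j\p_j\Big)\label{eq:Z}
\end{align}
satisfy $\DD\Phi\cdot Z=X\circ\Phi$. Since $(\cD-d_jq')y_j=0$, this equation is
\begin{equation}\label{eq:main}
x^\mu L\psi+V=G(\psi)-V_0\,L\psi-\sum_{j\ge1}V_j\p_j\psi ,
\end{equation}
where
\begin{equation}\label{eq:G}
G_j(\psi)=\frac1{u(x)}\sum_ke^{-w(j,k)q(x)}f_{j,k}(x+\psi_0)\prod_{i\ge1}(y_i+\psi_i)^{k_i}-\begin{cases}x^\mu&\text{if }j=0,\\0&\text{if }j\ge1.\end{cases}
\end{equation}
Set
\[
\Gamma=\sum_{j,k}e^{|w(j,k)|\,\|q\|}\,3^{|k|}\,|f_{j,k}|_{3\rho}.
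\]
On the ball $\|\psi\|\le\min(\rho,1)$ we have $\|x+\psi_0\|\le2\rho$ and $\|y_i+\psi_i\|\le2$. Hence, if $\Gamma<\infty$, the map $G$ is bounded and Lipschitz on this ball. Both constants are bounded in terms of $\Gamma$, $\rho$, $\mu$ and $|1/u|_\rho$ only. Note also that rescaling each $y_j$ by $\delta^{d_j}$ multiplies $f_{j,k}$ by $\delta^{w(j,k)}$.

We use two twists. Each comes with a closed subspace $\cH\subset\cB^{n+1}$ and a small parameter $\theta$.
\begin{itemize}
\item[(A)] The integer $s$ is arbitrary, $q=(x/\rho)^s$, and $d_1=\dots=d_n=1$. We take $\cH=\cB^{n+1}$ and $\theta=1/s$.
\item[(B)] We have $s=1$ and $q=Cx$ with $C>0$, and $b\le d_1,\dots,d_n\le2b-1$ for some integer $b\ge1$. We take for $\cH$ the space of vectors all of whose terms have positive weight, and $\theta=1/C$.
\end{itemize}
The next statement is proved in section \ref{sec:key}.

\begin{prop}\label{prop:div}
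There is $K\ge1$, depending only on $\rho$ and $\mu$, with the following property. In both cases there are linear operators $\cP,\cJ$ on $\cH$, acting separately on each coefficient $h_{j,k}$, such that
\[
h=x^\mu L\cP h+\cJ h,\qquad\|\cJ h\|\le K\|h\|,\qquad\|L\cP h\|\le K\|h\|,\qquad\|\cP h\|_1\le K\theta\|h\| .
\]
Moreover $\cJ h$ is polynomial in $x$, of degree less than $\mu+s$ in case \textup{(A)} and less than $\mu$ in case \textup{(B)}.
\end{prop}

Put $\eps_0=1/(8K^2)$.

\begin{lem}\label{lem:fix}
For every $M\ge1$ there is $\theta_0>0$, depending only on $\rho,\mu,M$, with the following property. In case \textup{(A)} let $V^0=0$. In case \textup{(B)} let $V^0\in\cB^{n+1}$ have only terms of weight zero, with $V^0_0=0$. Suppose that $G-V^0$ maps the ball of radius $\min(\rho,1)$ of $\cH$ into $\cH$ and is $M$-Lipschitz, and that
\[
\|G(0)\|\le M,\qquad\|V^0\|\le M,\qquad\|G_0(0)\|\le\eps_0/2,\qquad\theta\le\theta_0 .
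\]
Then \eqref{eq:main} has a solution $\psi=\cP h$, $V=V^0+\cJ h$, with $h\in\cH$ and $\|\psi\|_1\le5KM\theta$. If $f_0=x^\mu$, then $\psi_0=V_0=0$.
\end{lem}

\begin{proof}
With $\psi=\cP h$ and $V=V^0+\cJ h$, equation \eqref{eq:main} becomes $h=\cF(h)$, where
\[
\cF(h)=G(\psi)-V^0-V_0\,L\psi-\sum_{j\ge1}V_j\p_j\psi .
\]
In case (B) the last two terms lie in $\cH$, because weights add. Give $\cH$ the equivalent norm
\[
N(h)=\max\Big(\frac{\|h_0\|}{\eps_0},\ \frac1{4M}\sum_{j\ge1}\|h_j\|\Big).
\]
Then $N(\cF(0))\le1/2$. On the unit ball of $N$ we have $\|h\|\le5M$, hence $\|\psi\|_1\le5KM\theta$. So $\cF$ is defined on this ball when $\theta$ is small.

The term $V_0\,L\psi$ is the value at $(h,h)$ of the bilinear map $(h,\tilde h)\mapsto(\cJ h)_0\,L\cP\tilde h$. The operators act componentwise, so this map has $N$-norm at most $K^2\eps_0=1/8$. The term is therefore $\frac14$-Lipschitz on the unit ball. The terms $G(\psi)$ and $\sum V_j\p_j\psi$ have Lipschitz constants $O(\theta)$, with a constant depending only on $K$ and $M$. For small $\theta$, the map $\cF$ is thus a $\frac12$-contraction of the unit ball into itself.

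If $f_0=x^\mu$, then $\cF$ preserves the closed subspace $h_0=0$, which therefore contains the fixed point.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}

\begin{proof}
We may assume $X\ne0$. Choose as $x$-axis a line on which $X$ does not vanish identically. For a generic linear form $x$ we then have $f_0(x,0)\not\equiv0$, and we can arrange \eqref{eq:axis}. If $f_0=x^{r+1}$, we keep the given coordinates.

We use the twist (A), for which $\|q\|=1$ for every $s$. Rescale $y$ by a small $\delta$, so that $\Gamma<\infty$. By \eqref{eq:axis}, the series $G_0(0)$ contains only terms with $k\ne0$, and these have positive weight. So $\|G_0(0)\|\le\eps_0/2$ for $\delta$ small enough, uniformly in $s$. Fix such a $\delta$. The number $\Gamma$ does not depend on $s$, so there is an $M$ for which Lemma \ref{lem:fix} applies for all large $s$. We obtain $\Phi$ and $Z$ with $\DD\Phi\cdot Z=X\circ\Phi$, and $Z$ is polynomial in $x$.

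By Cauchy's estimates, $\psi$ and its first derivatives are $O(1/s)$ for $|x|<\rho/2$ and $|y|<1/2$. For large $s$, the map $\Id+\psi$ thus has a zero $z$ near the origin, and its differential at $z$ is invertible. By \eqref{eq:Phi}, $\Phi(z)=0$, and $\DD\Phi(z)$ is the product of an invertible diagonal matrix with $\DD(\Id+\psi)(z)$. Hence $\Phi$ conjugates the germ of $Z$ at $z$ to $X$. A translation moves $z$ to the origin and keeps $Z$ polynomial in $x$.

If $f_0=x^{r+1}$, then $\psi_0=0$ and $z$ lies in $\{x=0\}$. The conjugacy is then fibered.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sep} and of its corollaries}

\begin{proof}[Proof of Theorem \ref{thm:sep}]
Take the separatrix as $x$-axis and arrange \eqref{eq:axis}. Then $f_j(x,0)=0$ for $j\ge1$. Write
\[
(f_1,\dots,f_n)=u(x)A(x)y+O(|y|^2).
\]
A change $y\mapsto H(x)y$ preserves \eqref{eq:axis} and acts as a gauge transformation on the system $x^\mu y'=A(x)y$. By Theorem \ref{thm:Bo} we may assume that $A$ is block upper triangular, and that its block diagonal part $B(x)$ is polynomial of degree less than $\mu$.

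Let $b$ be the number of blocks. Put $d_j=b+i-1$ if $y_j$ belongs to the $i$-th block. The weights of the terms of $X$ are then as follows.
\begin{itemize}
\item The terms $f_0(x,0)$ and $u(x)B(x)y$ have weight $0$.
\item The other terms of $f_0$, and the linear terms above the diagonal blocks, have positive weight.
\item The nonlinear terms of $f_1,\dots,f_n$ have weight at least $2b-(2b-1)=1$.
\end{itemize}
Moreover $w\ge b|k|-(2b-1)$, which gives
\begin{equation}\label{eq:kw}
|k|\le2w\qquad\text{whenever }w=w(j,k)\ge1 .
\end{equation}

We use the twist (B), with $V^0=(0,B(x)y)$. For $\psi\in\cH$, the substitution in \eqref{eq:G} changes each term only by terms of higher weight. Hence $G(\psi)-V^0\in\cH$.

Let $\Gamma_0$ be the contribution of the terms of weight zero to $\Gamma$. It depends neither on $C$ nor on a rescaling of the $y_j$ by $\delta^{d_j}$. Choose $M\ge\|V^0\|$ which bounds $\|G(0)\|$ and the Lipschitz constant of $G$ whenever $\Gamma\le\Gamma_0+1$. Next choose $C\ge1/\theta_0$.

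Finally rescale by $\delta^{d_j}$. The terms of positive weight then contribute
\[
\sum_{w(j,k)\ge1}\big(\delta e^{C\rho}\big)^{w(j,k)}\,3^{|k|}\,|f_{j,k}|_{3\rho}
\]
to $\Gamma$. By \eqref{eq:kw}, this sum tends to $0$ with $\delta$. For small $\delta$ we thus have $\Gamma\le\Gamma_0+1$ and $\|G_0(0)\|\le\eps_0/2$, and Lemma \ref{lem:fix} applies.

Since $\psi\in\cH$, we have $\psi(x,0)=0$, and the matrix of the $\p_i\psi_j(0)$, with $i,j\ge1$, is strictly triangular. Hence $\Phi$ fixes the origin and $\DD\Phi(0)$ is invertible. The vector $V$ vanishes for $y=0$ and has degree less than $\mu$ in $x$. So \eqref{eq:Z} has the form \eqref{eq:Zsep}, with $W=x^\mu+V_0$ and $D_j=Cd_j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:affine}]
No multiple $k\lambda$ with $k\ge2$ is an eigenvalue. By the classical theorem of Briot--Bouquet and Poincar\'e, the equation $\lambda t\gamma'(t)=X(\gamma(t))$ has a convergent solution with $\gamma(0)=0$ and $\gamma'(0)$ an eigenvector for $\lambda$. This is a smooth separatrix with $\mu=1$ and $u=\lambda$.

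In the proof above the blocks have size one, so $b=n$ and $D_j=C(n+j-1)$. Taking $Cx$ as new variable in \eqref{eq:Zsep} gives the stated form.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:birk}]
Replace $y$ by $y-\gamma(x)$, and apply the proof of Theorem \ref{thm:sep} with $\mu=r+1$ and $u=1$. All the preliminary changes are fibered, and $\psi_0=V_0=0$ by Lemma \ref{lem:fix}.

In the linear case take $\gamma=0$. The map $\cF$ preserves the closed subspace where $h_0=0$ and $h_1,\dots,h_n$ are linear in $y$. So $\psi$ and $V$ are linear in $y$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:quad}}

After rescaling $x$ and multiplying $Y$ by a constant, we may assume $\lambda=1$. We use the notation of Theorem \ref{thm:B}. Put $S=y_1\p_1-y_2\p_2$ and $\tau_t(y)=(ty_1,t^{-1}y_2)$. For $\kappa>0$, the twist $T(x,y)=(x,\tau_{e^{\kappa x}}(y))$ takes $Y_0$ to
\[
Y_\kappa=Y_0+\kappa x^2S .
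\]
The next statement is proved in section \ref{sec:key}.

\begin{prop}\label{prop:ext}
There is $\eta>0$ such that the following holds for every small $\eps>0$ and all sufficiently large $\kappa$. The germs $T\circ\Psi^\pm\circ T^{-1}$ extend to fibered holomorphic maps $\Psi^\pm_\kappa$ on $(\pm\Sigma)\times\{|y|<\eta\}$. These maps preserve $Y_\kappa$ and satisfy
\[
|\Psi_\kappa^\pm(x,y)-y|\le\eps\chi(x).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:quad}]
We first factor the twisted Stokes maps on the Riemann sphere, by an integral equation of the type used in \cite{Te} and \cite{GMN}. Consider pairs of holomorphic maps
\[
g_\pm:U_\pm\times\{|y|<\eta/4\}\to\C^2
\]
bounded by $\eta/4$. Put $\varphi_\pm=y+g_\pm$, and define
\[
g=\Psi^+_\kappa\circ\varphi_--\varphi_-\ \text{ over }\Sigma,\qquad g=\varphi_+-\Psi^-_\kappa\circ\varphi_+\ \text{ over }-\Sigma .
\]
Then $|g|\le\eps\chi$. By Cauchy's estimates, $g/\chi$ depends on the pair with Lipschitz constant at most $4\eps/\eta$. Lemma \ref{lem:CH} turns $g$ into a new pair, and for small $\eps$ this defines a contraction. Its fixed point satisfies
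\begin{equation}\label{eq:RH}
\varphi_\pm=\Psi^\pm_\kappa\circ\varphi_\mp\ \text{ over }\pm\Sigma,\qquad|\varphi_\pm-y|\le\frac{K_1\eps}{1+|x|}.
\end{equation}

We now pull back $Y_\kappa$. For $|y|<\eta/8$ the matrix $\DD_y\varphi_\pm$ is uniformly close to the identity. Let $Y_\kappa^y$ be the $y$-component of $Y_\kappa$. The pull-back of $Y_\kappa$ by $\varphi_\pm$ has $x$-component $x^2$ and $y$-component
\[
F=(\DD_y\varphi_\pm)^{-1}\big(Y_\kappa^y(x,\varphi_\pm)-x^2\p_x\varphi_\pm\big).
\]
The two expressions agree over $U_+\cap U_-$, because $\Psi_\kappa^\pm$ preserves $Y_\kappa$. So $F$ is holomorphic on $\C^*\times\{|y|<\eta/8\}$.

On the half-plane $\pm\Im x\ge0$, Cauchy's estimates and \eqref{eq:RH} show that $x\p_x\varphi_\pm$ and $\DD_y\varphi_\pm-\Id$ are $O\big((1+|x|)^{-1}\big)$. Hence $F$ is bounded near $x=0$, and $F=\kappa x^2(y_1,-y_2)+O(|x|)$ at infinity. By Liouville's theorem the pull-back is
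\[
Z=x^2\p_x+R_0+xR_1+\kappa x^2S ,
\]
where $R_0$ and $R_1$ depend on $y$ alone.

It remains to compare $Z$ with $Y$. The common limit of $\varphi_\pm$ at $x=0$ is a holomorphic map close to the identity, so it has a zero $y^*$ near the origin. Put
\[
\Theta_\pm=\Phi_\pm^{-1}\circ T^{-1}\circ\varphi_\pm ,
\]
for small $x\in U_\pm$ and $y$ near $y^*$. These maps take $Z$ to $Y$. By \eqref{eq:RH} and the definition of $\Psi^\pm$, they agree over $U_+\cap U_-$. They are bounded, so they define a fibered holomorphic germ $\Theta$ at $(0,y^*)$, with $\Theta(0,y^*)=0$.

Since $\DD_y\Phi_\pm$ tends to the identity at the origin, $\det\DD_y\Theta$ is bounded away from zero. Thus $\Theta$ is a conjugacy. Translating $y^*$ to the origin gives the stated form, with $(b_1,b_2)=y^*$.

If $Y$ is transversally Hamiltonian, then $\det\DD_y\Psi^\pm_\kappa=1$. The functions $\det\DD_y\varphi_\pm$ then glue to a bounded holomorphic function of $x\in\C^*$, which tends to $1$ at infinity. It is therefore equal to $1$, and so is $\det\DD_y\Theta$.
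\end{proof}

\begin{rem}
For large $\kappa$, the field $Z$ is built from $Y_0$ and $\Psi^\pm$ alone. These are the invariants of \cite[Theorem 1.15]{B}. Germs which are conjugate by a fibered map tangent to the identity thus receive the same representative, for all large $\kappa$.
\end{rem}

\section{Twisted division and twisted Stokes maps: proofs of Propositions \ref{prop:div} and \ref{prop:ext}}\label{sec:key}

\subsection{Proof of Proposition \ref{prop:div}}

The twist (A) requires a uniform estimate for an equation in one variable.

\begin{lem}\label{lem:ode}
There is an absolute constant $K_2$ with the following property. Let $0\le\beta<1$, let $w\ge-1$ be an integer, and let $h$ be holomorphic and bounded on $\Delta$. Then there are a holomorphic function $\phi$ on $\Delta$ and a constant $\sigma$, both linear in $h$, such that
\[
(\xi\p_\xi+\beta+w\xi)\phi=h-\sigma,\qquad|\sigma|\le2|h|_\Delta,\qquad|\phi|_\Delta\le\frac{K_2}{w+2}|h|_\Delta .
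\]
\end{lem}

\begin{proof}
If $w\le8$, take $\sigma=h(0)$ and
\[
\phi(\xi)=\xi\int_0^1t^\beta e^{-w\xi(1-t)}h^\flat(t\xi)\,dt .
\]
This solves the equation, and $|\phi|_\Delta\le3e^8|h|_\Delta$.

If $w\ge9$, put $\Lambda g=I_w(g^\flat)$. By \eqref{eq:Im} we have $\xi(\p_\xi+w)\Lambda g=g-g(0)$, and $\Lambda$ has norm at most $3\sqrt2/w\le1/2$. So the equation $g+\beta\Lambda g=h$ has a unique solution, and $|g|_\Delta\le2|h|_\Delta$. Take $\phi=\Lambda g$ and $\sigma=g(0)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:div}]
We treat each coefficient separately. Let $h\in\cA_s$ be the coefficient of $y^k$ in the component $j$, and let $w$ be its weight. We must write
\begin{equation}\label{eq:coef}
h=x^\mu(\p_x+wq')\phi+V ,
\end{equation}
with $V$ a polynomial, $\|V\|\le K\|h\|$ and $(1+|k|)\|\phi\|\le K\theta\|h\|$. The bound on $L\cP$ then follows after enlarging $K$, since \eqref{eq:coef} gives $(\p_x+wq')\phi=Q_\mu(h-V)$.

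\emph{Case} (B). Here $\xi=x/\rho$ and $w\ge1$. Take $V=J_\mu h$ and $\phi=\rho\,I_{wC\rho}(Q_\mu h)$. By \eqref{eq:Im}, equation \eqref{eq:coef} holds and
\[
\|\phi\|\le\frac{\sqrt2}{wC}\,\|Q_\mu h\| .
\]
As in \eqref{eq:kw}, the bounds on the $d_j$ give $1+|k|\le3w$. The estimates follow.

\emph{Case} (A). Here $w\ge-1$ and $1+|k|\le w+2$. Since $xq'=s\xi$, for every function $\phi_i$ of $\xi$ we have
\[
x(\p_x+wq')\big((x/\rho)^i\phi_i\big)=s\,(x/\rho)^i\big(\xi\p_\xi+\tfrac is+w\xi\big)\phi_i .
\]
Write $Q_{\mu-1}h=\sum_{i<s}(x/\rho)^ih_i(\xi)$. Apply Lemma \ref{lem:ode} to each $h_i$ with $\beta=i/s$, obtaining $\phi_i$ and $\sigma_i$. Put
\[
\phi=\frac1s\sum_{i<s}(x/\rho)^i\phi_i(\xi),\qquad V=J_{\mu-1}h+x^{\mu-1}\sum_{i<s}\sigma_i\,(x/\rho)^i .
\]
Then \eqref{eq:coef} holds, and $V$ has degree less than $\mu+s$. Moreover
\[
\|\phi\|\le\frac{K_2}{s(w+2)}\,\|Q_{\mu-1}h\|,\qquad\sum_i|\sigma_i|\le2\,\|Q_{\mu-1}h\| .
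\]
The norms of the operators in \eqref{eq:taylor} are bounded independently of $s$, which gives the estimates.
\end{proof}

\subsection{Proof of Proposition \ref{prop:ext}}

\begin{proof}
The symmetry $(x,y_1,y_2)\mapsto(-x,y_2,y_1)$ exchanges the two cases, so we treat $\Psi=\Psi^+$. Choose $\delta>0$ and $0<x_0<1/2$ such that Theorem \ref{thm:B}(3) holds for $|y|<\delta$ and $|x|<2x_0$. Let $\gamma_{j,k}(x)$ be the coefficient of $y^k$ in the $j$-th component of $\Psi-y$. Then
\[
|\gamma_{j,k}(x)|\le Ae^{-B/|x|}\delta^{-|k|}.
\]
Passing from $\Psi$ to $\tau_t\circ\Psi\circ\tau_t^{-1}$ multiplies $\gamma_{j,k}$ by $t^{-m}$, where $m=k_1-k_2-1$ for $j=1$ and $m=k_1-k_2+1$ for $j=2$. By Theorem \ref{thm:B}(3), only monomials with $m\ge1$ occur. They have the form $v^{k_2}y_1^{e}$ with $0\le e\le m+1$.

Put $K_0=2^{\Re a}e^{\pi|\Im a|/4}$. Fix $\eta>0$ such that $4K_0\eta^2\le\delta^2/2$, and such that $c$ is holomorphic with $|c|\le1$ on the disc $|v|<4K_0\eta^2$. In particular $\eta<\delta/2$.

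\smallskip
\emph{Small $x$.} On $\Sigma$ we have $|e^{\kappa x}|\ge e^{\kappa|x|/\sqrt2}$. For $|x|<2x_0$ and $|y|<\eta$, the series of $T\circ\Psi\circ T^{-1}$ therefore converges to a map $\Psi_\kappa$ with
\[
|\Psi_\kappa-y|\le4A\exp\Big(-\frac B{|x|}-\frac{\kappa|x|}{\sqrt2}\Big).
\]
This is at most $\eps|x|^2$ when $\kappa$ is large. The map $\Psi_\kappa$ preserves $Y_\kappa$ near the origin, hence on its whole domain.

\smallskip
\emph{The fiber $x=x_0$.} Let $H_t$ be the series of $\tau_t\circ\Psi(x_0,\cdot)\circ\tau_t^{-1}$. Let $\ell\ge\delta$, and suppose that $|y_1y_2|\le\delta^2/2$, $|y_1|\le\ell$ and $|t|\ge2\ell/\delta$. Then this series converges, and
\begin{equation}\label{eq:Ht}
|H_t(y)-y|\le A\sum_{k_2\ge0}2^{-k_2}\sum_{m\ge1}\Big(\frac\ell\delta\Big)^{m+1}|t|^{-m}\le\frac{4A\ell^2}{\delta^2|t|}.
\end{equation}

\smallskip
\emph{Large $x$.} Let $x\in\Sigma$ with $|x|>x_0/2$. Join $x$ to $x_0$ by a radial segment followed by an arc of the circle $|t|=x_0$. Since $\Re a>0$, we have $|(t/x)^a|\le K_0$ on this path.

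Along a leaf of $Y_0$, the product $y_1y_2$ is proportional to $x^a$. So if $|v|<4\eta^2$, the leaf through $(x,y)$ reaches the fiber over $x_0$ at the point
\[
F_x(y)=\big(m_1(x,v)\,y_1,\ m_2(x,v)\,y_2\big),
\]
where
\[
m_1=\Big(\frac{x_0}x\Big)^{a_1}\exp\Big(-\int_x^{x_0}\frac{1+c\big(v\,(t/x)^a\big)}{t^2}\,dt\Big),\qquad m_1m_2=\Big(\frac{x_0}x\Big)^a .
\]
The inverse map is
\[
F_x^{-1}(y')=\Big(\frac{y_1'}{m_1(x,v')},\ \frac{y_2'}{m_2(x,v')}\Big),\qquad v'=y_1'y_2'\,(x/x_0)^a,
\]
and it is defined when $|v'|<4\eta^2$.

Below, $\Pi$ stands for various bounds of the form $C'(1+|x|)^{C'}$, with $C'$ independent of $\kappa$. For any such bound, $\Pi e^{-\kappa|x|/\sqrt2}$ tends to $0$ as $\kappa\to\infty$, uniformly for $|x|>x_0/2$. The integral in $m_1$ is bounded, so $|m_j|^{\pm1}\le\Pi$. For $|y|<\eta$ define
\[
\widetilde\Psi(x,y)=F_x^{-1}\circ H_{e^{\kappa x}}\circ F_x(y).
\]

We check that this makes sense for large $\kappa$. The point $y'=F_x(y)$ satisfies $|y'|\le\Pi$ and $|y_1'y_2'|\le K_0\eta^2$. By \eqref{eq:Ht}, the point $y''=H_{e^{\kappa x}}(y')$ is defined, and
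\[
|y''-y'|\le\Pi e^{-\kappa|x|/\sqrt2}.
\]
Hence $y_1''y_2''(x/x_0)^a$ differs from $v$ by at most $\Pi e^{-\kappa|x|/\sqrt2}<\eta^2$, and $F_x^{-1}(y'')$ is defined. Cauchy's estimates for $1/m_j$ on the disc of radius $2\eta^2$ now give, for large $\kappa$,
\[
|\widetilde\Psi(x,y)-y|\le\Pi e^{-\kappa|x|/\sqrt2}\le\eps\chi(x).
\]

\smallskip
\emph{Gluing.} The map $F_x$ commutes with every $\tau_t$. So the transport along $Y_\kappa$, from the fiber over $x$ to the fiber over $x_0$, is $F^\kappa_x=\tau_{e^{\kappa(x_0-x)}}\circ F_x$. The map $\Psi_\kappa$ preserves $Y_\kappa$, and $\Psi_\kappa(x_0,\cdot)=H_{e^{\kappa x_0}}$. For $(x,y)$ near $(x_0,0)$ we therefore have
\[
\Psi_\kappa(x,\cdot)=(F_x^\kappa)^{-1}\circ H_{e^{\kappa x_0}}\circ F_x^\kappa=\widetilde\Psi(x,\cdot).
\]
By the identity theorem, $\Psi_\kappa$ and $\widetilde\Psi$ agree for $x\in\Sigma$ with $x_0/2<|x|<2x_0$ and $|y|<\eta$. Together they give the required extension, which preserves $Y_\kappa$ by analytic continuation.
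\end{proof}

\section{Limits of the preparation theorem}\label{sec:limits}

\subsection{One variable is optimal}

\begin{prop}\label{prop:two}
For every $N\ge2$ there are germs of holomorphic vector fields in $\C^N$ which are not formally conjugate to any vector field that is polynomial in two of the variables.
\end{prop}

\begin{proof}
Let $E$ be the Banach space of vector fields of order at least two with absolutely summable Taylor coefficients. Their $\ell$-jets form a space $E_\ell$ of dimension $N\big(\binom{\ell+N}N-1-N\big)$. Formal diffeomorphisms act on $E_\ell$ through their $(\ell-1)$-jets, which form a group of dimension $N\big(\binom{\ell+N-1}N-1\big)$. The difference of these two dimensions grows like $\ell^{N-1}$.

Fix $m$. The elements of $E_\ell$ of degree at most $m$ in two given variables form a subspace of dimension $O(\ell^{N-2})$. For large $\ell$, its saturation under the group thus lies in a proper algebraic subset of $E_\ell$. The preimage of that subset in $E$ is closed and has empty interior. By Baire's theorem these preimages, for all $m$, do not cover $E$.
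\end{proof}

\subsection{Representatives cannot be unique}

We give the set of germs the Borel structure generated by the Taylor coefficients. The following example uses the classical mechanism of Liouville small divisors.

\begin{prop}\label{prop:borel}
There is a formal class of non-degenerate, div-integrable doubly-resonant saddle-nodes on which conjugacy by fibered maps tangent to the identity has no complete Borel invariant with values in a standard Borel space. In particular, no Borel map selects one representative in each conjugacy class.
\end{prop}

\begin{proof}
Choose a negative irrational number $a$ and pairs $(n_i,j_i)$ of positive integers, with $e_i=n_i+j_i$ strictly increasing and $|n_i+aj_i|\le e_i^{-e_i}$. Let $Y_0$ be the normal form of Theorem \ref{thm:B}(1) with $a_1=a_2=a/2$ and $c_1=c_2=0$. For $\sigma\in\{0,1\}^{\mathbb N}$ put
\[
Y^\sigma=Y_0+\Big(\sum_i\sigma_i\,x^{n_i+1}v^{j_i}\Big)S,\qquad\phi_\sigma=\sum_i\frac{\sigma_i\,x^{n_i}v^{j_i}}{n_i+aj_i}.
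\]
We have $Y_0(x^nv^j)=(n+aj)x^{n+1}v^j$ and $S(v)=0$. So the formal map $y\mapsto\tau_{\exp(-\phi_\sigma)}(y)$ takes $Y^\sigma$ to $Y_0$.

By the uniqueness in Theorem \ref{thm:B}(1), the only formal fibered map tangent to the identity which takes $Y^\sigma$ to $Y^{\sigma'}$ is
\[
y\mapsto\tau_{\exp(\phi_{\sigma'}-\phi_\sigma)}(y).
\]
It converges if and only if $\sigma_i=\sigma_i'$ for all large $i$.

A Borel invariant of $Y^\sigma$ is therefore a tail function of $\sigma$. By Kolmogorov's zero-one law it is constant almost everywhere for the uniform product measure. Each conjugacy class contains only countably many $Y^\sigma$, so the invariant is not complete.
\end{proof}

\end{document}
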